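\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{itemsep=3pt,topsep=5pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{quoted}[theorem]{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\Db}{\overline{\mathbb D}}
\newcommand{\An}{\mathcal C}
\newcommand{\id}{\operatorname{id}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\inr}{\operatorname{inr}}
\newcommand{\im}{\operatorname{Im}}
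\newcommand{\re}{\operatorname{Re}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\PM}{P\'erez-Marco}

\title{Naishul's theorem for semi-hyperbolic germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that, for germs of biholomorphisms of $\C^N$ with exactly one
eigenvalue of modulus one, this eigenvalue is a topological invariant up
to complex conjugation. This extends to every dimension the theorems of
Naishul ($N=1$) and of Lyubich, Radu and Tanase ($N=2$). The other
eigenvalues may lie on both sides of the unit circle, and the conjugacy
need not respect center manifolds. The proof computes a degree on the
disks bounded by the quasi-invariant curves of a hedgehog.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

Let
\[
 F:(\C^N,0)\longrightarrow(\C^N,0),\qquad N\ge1,
\]
be a germ of biholomorphism. An eigenvalue of $DF(0)$ is \emph{neutral}
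if it has modulus one. Two germs $F$ and $G$ are \emph{topologically
conjugate} if $h\circ F=G\circ h$ for a germ of homeomorphism $h$ fixing
$0$. We ask nothing of $h$ concerning orientation or regularity.

\begin{definition}
The germ $F$ is \emph{semi-hyperbolic} if $DF(0)$ has exactly one neutral
eigenvalue, counted with multiplicity. We denote this eigenvalue by
$\lambda(F)$.
\end{definition}

\begin{theorem}[Invariance of the neutral eigenvalue]\label{thm:main}
If two semi-hyperbolic germs $F$ and $G$ of $(\C^N,0)$ are topologically
conjugate, then
\begin{equation}\label{eq:main}
 \lambda(G)=\lambda(F)\qquad\text{or}\qquad
 \lambda(G)=\overline{\lambda(F)}.
\end{equation}
\end{theorem}

In the irrational case only one of the germs has to be holomorphic.

\begin{theorem}[Conjugacy to a smooth germ]\label{thm:smooth}
Let $F$ be semi-hyperbolic, with $\lambda(F)$ not a root of unity. Let
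$G$ be a germ of $C^\infty$ diffeomorphism of $(\R^{2N},0)$ whose neutral
eigenvalues form one simple non-real pair $\mu,\bar\mu$. If $F$ and $G$
are topologically conjugate, then $\lambda(F)\in\{\mu,\bar\mu\}$.
\end{theorem}

Let $s(F)$ be the number of eigenvalues of modulus less than one. When
$\lambda(F)$ has finite order $q$, let $m(F)$ be the multiplicity of $0$
as a fixed point of $F^q$, with $m(F)=\infty$ if this fixed point is not
isolated. These numbers complete the list of invariants when small
divisors do not interfere.

\begin{corollary}\label{cor:class}
Let $F,G$ be semi-hyperbolic germs of $(\C^N,0)$, and suppose that
$\lambda(F)=e^{2\pi i\alpha}$ with $\alpha$ rational or Brjuno. They are
topologically conjugate if and only if \eqref{eq:main} holds,
$s(F)=s(G)$ and, when $\alpha$ is rational, $m(F)=m(G)$.
\end{corollary}

A topological equivalence of foliations conjugates their holonomies, so
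the theorem also applies to leaves.

\begin{corollary}
Consider two topologically equivalent non-singular holomorphic
foliations, of any codimension. If the holonomies along two corresponding
loops in leaves are semi-hyperbolic, their neutral eigenvalues are equal
or complex conjugate.
\end{corollary}

Both alternatives in \eqref{eq:main} occur, as the conjugacy
$z\mapsto\bar z$ shows. Some restriction on the neutral eigenvalues is
needed. Cappell and Shaneson \cite{CS} found real linear maps of finite
order which are topologically but not linearly conjugate. Their
complexifications are topologically conjugate, and their spectra cannot
be matched by conjugating some of the eigenvalues.

\bigskip
\textbf{Background.}

\bigskip

For $N=1$, Theorem~\ref{thm:main} is due to Naishul \cite{Naishul}.
Gambaudo and P\'ecou \cite{GP}, Gambaudo, Le Calvez and P\'ecou
\cite{GLP} and Le Roux \cite{LeRoux} developed its purely planar side.
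\PM\ \cite{PM97} gave a proof using hedgehogs, and Ponce \cite{Ponce}
obtained a version for fibred maps.

For $N=2$, Lyubich, Radu and Tanase \cite[Theorem 5.3]{LRT} extended
Naishul's theorem to germs with one neutral and one attracting
eigenvalue, using the strong stable lamination of the hedgehog. This is
the closest earlier result. They also proved, in every dimension, that
the dynamics on a center manifold has a holomorphic model, and we use this
model. Topological normal forms for roots of unity, under a restriction
on resonances, were given by Di Giuseppe \cite{DG}.

\medskip

A new difficulty appears from dimension three on. If all the hyperbolic
eigenvalues are attracting, the strong stable manifold of $0$ has real
codimension two, and $\lambda(F)$ measures how orbits turn around it.
If attracting and repelling eigenvalues are both present, the strong
stable and unstable manifolds have real codimension at least four, and no
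loop links them. A center manifold is of no direct help, since a
conjugacy need not send it to a center manifold. The conjugacy does
preserve bounded orbits. But a non-linearizable hedgehog has empty
interior and connected complement, so it contains no loop around the
fixed point. To our knowledge this saddle case was open.

\medskip

We work instead with orbits which stay near the origin for a long finite
time. They are provided by \PM's quasi-invariant curves
\cite{PM95,PM26}, and we quote the estimates on these curves from
\cite{PM26}. The use of the maximum principle to pass from such a curve
to its interior is also his technique. We apply it to the hyperbolic
displacement of the closest returns. This shows that a point inside the
curve whose orbit stays small can be joined to the fixed point through
points with the same property (Proposition~\ref{prop:connected}). Leray's
product formula then forces the center component of the conjugacy to have
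degree $\pm1$ on the curve. The last step compares winding numbers along
an almost closed orbit, in the manner of \cite{GP}. Parabolic germs are
treated separately, by invariance of domain.

\medskip

We write $\D_r=\{|z|<r\}$ and $\norm{x}=\dist(x,\Z)$. A holomorphic germ
of $(\C,0)$ with neutral multiplier which is not linearizable is called
\emph{parabolic} if the multiplier is a root of unity, and \emph{Cremer}
otherwise.

\section{Center coordinates}\label{sec:center}

\begin{quoted}[Reduction principle, Palis and Takens \cite{PT}]
\label{input:reduction}
A germ of $C^\infty$ diffeomorphism at a fixed point is topologically
conjugate to the product of two maps: its restriction to a $C^1$ local
center manifold, and the restriction of its derivative to the sum of the
stable and unstable subspaces.
\end{quoted}

\begin{quoted}[Holomorphic center, Lyubich, Radu and Tanase \cite{LRT}]
\label{input:lrt}
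The restriction of a semi-hyperbolic germ $F$ of $(\C^N,0)$ to a $C^1$
local center manifold is quasiconformally, hence topologically, conjugate
to a holomorphic germ $f(z)=\lambda(F)z+O(z^2)$ of $(\C,0)$.
\end{quoted}

This is Theorem A of \cite{LRT}, together with its extension to $\C^N$ in
the same paper.

These two theorems lead to the following setting, which we keep
throughout. We are given a holomorphic germ $f$ and a germ of
homeomorphism $g$ of $(\C,0)$ with
\[
 f(z)=e^{2\pi i\alpha}z+O(z^2),\qquad g(w)=e^{2\pi i\beta}w+o(w),
 \qquad \alpha,\beta\in\R.
\]
We are also given hyperbolic linear automorphisms $A,A'$ of
finite-dimensional real vector spaces $X,X'$, and a germ of homeomorphism
$h:(\C\times X,0)\to(\C\times X',0)$ such that
\begin{equation}\label{eq:conj}
 h\circ(f\times A)=(g\times A')\circ h.
\end{equation}
The goal is to prove that $\beta\equiv\pm\alpha\pmod1$.

Let $\pi$ denote the projection to $\C$ in either product. Define
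continuous germs $\varphi,\eta,\psi$ and $\Theta_\tau$, $0\le\tau\le1$, by
\begin{equation}\label{eq:maps}
\begin{gathered}
 h(z,0)=(\varphi(z),\eta(z)),\qquad \psi(w)=\pi h^{-1}(w,0),\\
 \Theta_\tau(z)=\pi h^{-1}\bigl(\varphi(z),\tau\eta(z)\bigr).
\end{gathered}
\end{equation}
They vanish at $0$, and $\Theta_\tau$ is a homotopy from
$\Theta_0=\psi\circ\varphi$ to $\Theta_1=\id$. Since $A'$ is linear,
\eqref{eq:conj} gives
\begin{equation}\label{eq:equiv}
 \varphi\circ f=g\circ\varphi,\qquad \eta\circ f=A'\circ\eta,\qquad
 \Theta_\tau\circ f=f\circ\Theta_\tau.
\end{equation}
The map $\varphi$ need not be injective, and we do not know that its zero
at the origin is isolated. We also use the continuous branches
\begin{equation}\label{eq:ab}
 a(z)=\frac1{2\pi}\arg\frac{f(z)}z,\qquad
 b(w)=\frac1{2\pi}\arg\frac{g(w)}w,\qquad a(0)=\alpha,\quad b(0)=\beta.
\end{equation}

The letter $r$ will always denote a small radius. We take it so small
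that $f$ and $f^{-1}$ are univalent and mutually inverse near $\Db_{2r}$,
that $a$ and $b\circ\varphi$ are defined on $\Db_{2r}$, and that
\eqref{eq:equiv} holds on $\Db_{2r}$.

\begin{lemma}[The homotopy is short on long orbits]\label{lem:short}
For every $\varepsilon>0$ there is an integer $m$ with the following
property. If $f^t(z)\in\Db_{2r}$ for all $|t|\le m$, then
\[
 |\Theta_\tau(z)-z|<\varepsilon\qquad(0\le\tau\le1).
\]
\end{lemma}

\begin{proof}
Split $\eta=\eta^s+\eta^u$ along the stable and unstable subspaces of
$A'$. By \eqref{eq:equiv},
\[
 \eta^s(z)=(A')^{m}\eta^s(f^{-m}(z)),\qquad
 \eta^u(z)=(A')^{-m}\eta^u(f^{m}(z)).
\]
As $\eta$ is bounded on $\Db_{2r}$, the vector $\eta(z)$ is exponentially
small in $m$, uniformly in $z$. The lemma follows from the uniform
continuity of $h^{-1}$ on the compact set of all points
$(\varphi(z),\tau\eta(z))$ with $z\in\Db_{2r}$ and $0\le\tau\le1$.
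\end{proof}

\section{Degrees and winding numbers}\label{sec:degree}

We first isolate the properties of $f$ which the topological argument
uses. For $0<\varepsilon<r/4$ and an integer $Q\ge1$, put
\begin{equation}\label{eq:P}
 P(\varepsilon,Q)=\{\zeta:|f^t(\zeta)|<2\varepsilon
                   \text{ for }0\le t\le Q\}.
\end{equation}
Let $W(\varepsilon,Q)$ be the component of this open set containing $0$.

\begin{definition}\label{def:disks}
The germ $f$ \emph{has quasi-invariant disks} if the following holds for
every sufficiently small $r>0$, every $0<\varepsilon<r/4$ and every
$m\ge1$. There are integers $Q\ge q\ge m$, a bounded Jordan domain
$V\ni0$ with boundary $\Gamma$, and a closed topological annulus
$\An\subset\C\setminus\{0\}$ containing $\Gamma$, such that:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $f^t(\overline V\cup\An)\subset\Db_{2r}$ for $|t|\le4Q$, and
      $f^t(\Gamma)\subset\An$ for $0\le t\le q$;
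\item for every $z\in\An$ there is $0\le t\le Q$ with $|f^t(z)|\ge r/2$;
\item if $z\in V$ and $|f^t(z)|\le\varepsilon$ for $0\le t\le3Q$, then
      $z\in W(\varepsilon,Q)$;
\item some $z_*\in\Gamma$ with $|z_*|\ge r$ is joined to $f^q(z_*)$ by a
      path in $\An$ of diameter at most $\varepsilon$.
\end{enumerate}
\end{definition}

Every rotation has quasi-invariant disks. One takes $V=\D_r$,
$\An=\{r\le|z|\le2r\}$, and $Q=q\ge m$ with
$2\pi r\norm{q\alpha}\le\varepsilon$.

\begin{quoted}[Leray's product formula {\cite[Theorem 5.1]{Deimling}}]
\label{input:leray}
Let $V\subset\C$ be bounded and open. Let $\varphi:\overline V\to\C$ and
$\psi:\C\to\C$ be continuous, with $\psi\circ\varphi\ne0$ on
$\partial V$. Then the Brouwer degrees satisfy
\[
 \deg(\psi\circ\varphi,V,0)=\sum_O\deg(\varphi,V,O)\deg(\psi,O,0).
\]
Here $O$ runs over the bounded components of
$\C\setminus\varphi(\partial V)$, and $\deg(\varphi,V,O)$ is the degree
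over any point of $O$. Only finitely many terms are non-zero.
\end{quoted}

\begin{proposition}[Degree criterion]\label{prop:criterion}
In the setting of Section~\ref{sec:center}, if $f$ has quasi-invariant
disks, then $\beta\equiv\pm\alpha\pmod1$.
\end{proposition}

\begin{proof}
Fix $\delta>0$, and take $r$ so small that
\begin{equation}\label{eq:delta}
 |a-\alpha|\le\delta,\qquad |b\circ\varphi-\beta|\le\delta
 \qquad\text{on }\Db_{2r}.
\end{equation}
Extend $\psi$ continuously to $\C$ from a closed disk containing
$\varphi(\Db_{2r})$. Choose $\rho>0$ such that $|\psi|<r/4$ on $\D_\rho$.
Then choose $0<\varepsilon<r/4$ such that
\begin{equation}\label{eq:modulus}
 |\varphi(z)-\varphi(z')|<\rho
 \qquad\text{if }z,z'\in\Db_{2r}\text{ and }|z-z'|\le2\varepsilon.
\end{equation}
Take $m\ge1/\delta$ as in Lemma~\ref{lem:short}, and then $q,Q,V,\An$ as
in Definition~\ref{def:disks}. Write $W=W(\varepsilon,Q)$. Since
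$Q\ge m$, property (a) and Lemma~\ref{lem:short} give
\begin{equation}\label{eq:close}
 |\Theta_\tau(f^t(z))-f^t(z)|<\varepsilon
 \qquad(z\in\overline V\cup\An,\ 0\le t\le3Q,\ 0\le\tau\le1).
\end{equation}
Taking $\tau=0$ and recalling the choice of $\rho$, we get for the same
$z$ and $t$
\begin{equation}\label{eq:visible}
 |f^t(z)|\ge r/2\quad\Longrightarrow\quad|\varphi(f^t(z))|\ge\rho.
\end{equation}

\emph{Step 1: zeros of the homotopy.}
Suppose that $z\in\overline V\cup\An$ and $\Theta_\tau(z)=0$. By
\eqref{eq:equiv}, $\Theta_\tau$ vanishes at $f^t(z)$ for $0\le t\le3Q$.
So $|f^t(z)|<\varepsilon$ for these $t$, by \eqref{eq:close}. Property (b)
excludes $z\in\An$, and then (c) gives $z\in W$.

In particular no $\Theta_\tau$ vanishes on $\Gamma$, whence
\begin{equation}\label{eq:degree-one}
 \deg(\psi\circ\varphi,V,0)=\deg(\id,V,0)=1.
\end{equation}
Since $\psi(0)=0$, we also see that $\varphi$ has no zero on $\An$.

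\emph{Step 2: the degree of $\varphi$.}
We claim that $\varphi(W)$ and $\varphi(\Gamma)$ are disjoint. Suppose
$\varphi(\zeta)=\varphi(z)$ with $\zeta\in W$ and $z\in\Gamma$. By
\eqref{eq:equiv},
\[
 \varphi(f^t(\zeta))=\varphi(f^t(z))\qquad(0\le t\le Q).
\]
The left side always has modulus less than $\rho$, by \eqref{eq:P} and
\eqref{eq:modulus}. The right side has modulus at least $\rho$ for some
$t$, by (b) and \eqref{eq:visible}. This proves the claim. The connected
set $\varphi(W)$ therefore lies in the component $O_0$ of
$\C\setminus\varphi(\Gamma)$ containing $0$.

Consider a non-zero term of the product formula, indexed by $O$. Its first
factor is non-zero, so $O\subset\varphi(V)$. Its second factor is
non-zero, so $O$ contains a zero of $\psi$. Write this zero as
$\varphi(z)$ with $z\in V$. Then $\Theta_0(z)=0$, so $z\in W$ by Step~1,
and $O=O_0$. Thus the sum has at most one non-zero term. By
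\eqref{eq:degree-one} it has exactly one, and
\[
 \deg(\varphi,V,0)\deg(\psi,O_0,0)=1.
\]
Consequently $D:=\deg(\varphi,V,0)$ is $1$ or $-1$.

\emph{Step 3: comparison of the angles.}
The curve $\Gamma$ winds once around $0$, so it generates $\pi_1(\An)$.
The function $\varphi(z)/z^D$ has no zero on $\An$ and has winding number
zero along $\Gamma$. It therefore has a continuous argument $2\pi\theta$
on $\An$.

The curves $\Gamma$ and $f(\Gamma)$ intersect. Otherwise one of the Jordan
domains $V$, $f(V)$ would be relatively compact in the other, and
Schwarz's lemma would give $|f'(0)|\ne1$. Hence
\[
 \Lambda=\bigcup_{0\le t<q}f^t(\Gamma)
\]
is connected. By (a), both $\Lambda$ and $f(\Lambda)$ lie in $\An$. The
first relation in \eqref{eq:equiv} shows that
\begin{equation}\label{eq:cocycle}
 k=\theta(f(z))-\theta(z)-b(\varphi(z))+Da(z)
\end{equation}
is an integer for every $z\in\Lambda$. By continuity it does not depend
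on $z$. Sum \eqref{eq:cocycle} over the points $f^t(z_*)$, $0\le t<q$.
With \eqref{eq:delta} we obtain
\[
 q\,|\beta-D\alpha+k|\le2q\delta+|\theta(f^q(z_*))-\theta(z_*)|.
\]
On the path given by (d) we have $|z-z_*|<|z_*|$ and, by
\eqref{eq:modulus} and \eqref{eq:visible},
\[
 |\varphi(z)-\varphi(z_*)|<\rho\le|\varphi(z_*)|.
\]
So $\arg z$ and $\arg\varphi(z)$ each change by less than $\pi/2$ between
the ends of this path, and $\theta$ changes by less than $1/2$. It follows
that
\[
 \norm{\beta-D\alpha}\le2\delta+\frac1{2q}\le3\delta.
\]
The sign $D$ may depend on $\delta$, but letting $\delta\to0$ gives
$\min(\norm{\beta-\alpha},\norm{\beta+\alpha})=0$.
\end{proof}

\section{External coordinates}\label{sec:external}

In this section and the next two, $f$ is a Cremer germ. We shall prove
that it has quasi-invariant disks. Fix $r$ so small that, in addition to
the earlier requirements,
\begin{equation}\label{eq:a-small}
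 |a-\alpha|\le\tfrac12\norm{\alpha}\qquad\text{on }\Db_{2r}.
\end{equation}
Let $\HH$ be the upper half-plane.

\begin{quoted}[Hedgehogs, \PM]\label{input:hedgehog}
There is a compact connected set $K\subset\Db_r$, with connected
complement and empty interior, such that
\[
 0\in K,\qquad K\cap\partial\D_r\ne\varnothing,\qquad f(K)=K.
\]
Let $\Psi:\HH\to\C\setminus K$ be a $1$-periodic holomorphic map inducing
an isomorphism from $\HH/\Z$, with $\Psi(w)\to\infty$ as
$\im w\to\infty$. There is a lift $E:\R\to\R$ of an orientation-preserving
analytic circle diffeomorphism, with irrational rotation number, whose
holomorphic extension satisfies $f\circ\Psi=\Psi\circ E$ on a strip
$0<\im w<\Delta$.
\end{quoted}

The set $K$ and the map $E$ are given by \cite[Theorems 1 and 2]{PM97}.
For the empty interior, see \cite[Proposition 12.4]{PM26}.

Let $\omega$ be the rotation number of the lift $E$, and let $p_n/q_n$ be
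its convergents. Put $\delta_n=|q_n\omega-p_n|$. Denjoy's theorem gives an
increasing homeomorphism $H$ of $\R$, commuting with integer translations,
such that $E(H(t))=H(t+\omega)$.

The \emph{return interval} $I_n(x)$ is the closed interval with endpoints
$x$ and $E^{q_n}(x)-p_n$. Let $\ell_n(x)$ be its length. For a given $n$,
all these intervals lie on the same side of their base point $x$. They are
exactly the images under $H$ of the intervals of length $\delta_n$. The
function $\ell_n$ is positive, analytic and $1$-periodic, and
$\max\ell_n\to0$.

\begin{quoted}[Denjoy--Yoccoz estimates, \PM\ \cite{PM26}]\label{input:dy}
There are constants $B\ge1$ and $c>0$ such that the following holds for
all large $n$ and all $x\in\R$.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item We have $|\ell_n'(x)|\le B$, and
      $B^{-1}\ell_n(x)\le\ell_n(u)\le B\ell_n(x)$ for $u\in I_n(x)$.
\item Let $w=x+is\ell_n(x)$ with $0<s\le c$, let $0\le j\le q_{n+1}$, and
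      put $x_j=E^j(x)$. Then $E^j(w)$ is defined,
      $f^j(\Psi(w))=\Psi(E^j(w))$, and
      \[
       |E^j(w)-x_j|\le Bs\,\ell_n(x_j),\qquad
       \im E^j(w)\ge B^{-1}s\,\ell_n(x_j).
      \]
\end{enumerate}
\end{quoted}

This combines Lemma 6.3 and Propositions 7.1 and 10.2 of \cite{PM26}, with
the constants merged into one.

From now on $n$ is large, and we write
\[
 q=q_n,\qquad Q=q_{n+1}.
\]
For $z=\Psi(x+is\ell_n(x))\in\C\setminus K$, define the \emph{angle} and
the \emph{height} of $z$ by
\[
 \vartheta(z)=H^{-1}(x)\bmod1,\qquad \sigma(z)=s.
\]
The pair $(\vartheta,\sigma)$ is a homeomorphism from $\C\setminus K$ onto
$(\R/\Z)\times(0,\infty)$. The height depends on $n$, as do the domains
defined below. Set
\[
 M=3B,\qquad c_0=\min\Bigl(c,\frac1{2B^2}\Bigr).
\]

\begin{lemma}[Angles and heights along an orbit]\label{lem:coordinates}
If $z\in\C\setminus K$, $\sigma(z)\le c_0$ and $0\le j\le Q$, then
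\[
 M^{-1}\sigma(z)<\sigma(f^j(z))<M\sigma(z),\qquad
 \norm{\vartheta(f^j(z))-\vartheta(z)-j\omega}\le\delta_n.
\]
\end{lemma}

\begin{proof}
Write $z=\Psi(w)$ as in Theorem~\ref{input:dy}, and put $u=\re E^j(w)$.
Then $|u-x_j|\le\ell_n(x_j)/(2B)$. The bound on $\ell_n'$ gives
\[
 \tfrac12\ell_n(x_j)\le\ell_n(u)\le\tfrac32\ell_n(x_j).
\]
Hence $\sigma(f^j(z))=\im E^j(w)/\ell_n(u)$ lies between $2s/(3B)$ and
$2Bs$. Moreover, $|u-x_j|\le\min(\ell_n(u),\ell_n(x_j))$. So one of the
points $u,x_j$ belongs to the return interval of the other, and
$|H^{-1}(u)-H^{-1}(x_j)|\le\delta_n$. Finally,
$H^{-1}(x_j)=H^{-1}(x)+j\omega$.
\end{proof}

For $-1\le k\le7$, put
\[
 s_k=M^{k-6}c_0,\qquad \Omega_k=K\cup\{\sigma<s_k\}.
\]
The numbers $s_k$ do not depend on $n$. Each $\Omega_k$ is a Jordan domain
containing $K$, bounded by the curve $\{\sigma=s_k\}$. We have
$\max\ell_n\to0$, and $\dist(\Psi(w),K)\to0$ uniformly as $\im w\to0$.
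Thus $\overline{\Omega_7}$ eventually lies in any given neighborhood of
$K$. In particular we may assume $\overline{\Omega_7}\subset\D_{2r}$.

\begin{lemma}[Nested domains]\label{lem:nested}
For $0\le k\le5$ and $|t|\le Q$, we have
$f^t(\overline{\Omega_k})\subset\Omega_{k+1}$.
\end{lemma}

\begin{proof}
For $0\le t\le Q$ this follows from Lemma~\ref{lem:coordinates} and
$f(K)=K$, and it holds for $k=6$ too. In particular, $f^t$ is univalent
near $\overline{\Omega_6}$. If $k\le5$, then $f^t(\Omega_{k+1})$ is a
Jordan domain containing $K$, and its boundary lies in $\{\sigma>s_k\}$.
It must therefore contain the connected set $\overline{\Omega_k}$. This
is the assertion for $f^{-t}$.
\end{proof}

\section{Hyperbolic displacement of the closest returns}
\label{sec:displacement}

For a simply connected domain $U\subsetneq\C$, let $\rho_U|dz|$ be its
hyperbolic metric of curvature $-1$, and let $d_U$ be the corresponding
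distance. Let $\inr(U)$ be the supremum of the radii of the Euclidean
disks contained in $U$. The theorems of Koebe and Schwarz give
\begin{equation}\label{eq:koebe}
 \frac1{2\dist(z,\partial U)}\le\rho_U(z)\le\frac2{\dist(z,\partial U)}.
\end{equation}
Thus the Euclidean length of a path in $U$ is at most $2\inr(U)$ times its
hyperbolic length. In particular,
\begin{equation}\label{eq:inradius}
 |z-z'|\le2\inr(U)\,d_U(z,z').
\end{equation}
The domains $\Omega_7$ shrink to $K$, which has empty interior. Hence
\begin{equation}\label{eq:thin}
 \varepsilon_n:=\inr(\Omega_7)\longrightarrow0\qquad(n\to\infty).
\end{equation}
We measure hyperbolic distances in
\[
 U=\Omega_4.
\]

\begin{lemma}[Short paths]\label{lem:paths}
There is a constant $L>0$, independent of $n$, with the following
property. If $z,z'$ have heights in $[s_{-1},s_3]$ and
$\norm{\vartheta(z)-\vartheta(z')}\le2\delta_n$, then they are joined by a
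path of hyperbolic length at most $L$ in $U$. Along this path the height
stays between $\sigma(z)$ and $\sigma(z')$.
\end{lemma}

\begin{proof}
Move from $z$ at constant height until the angle is $\vartheta(z')$, and
then move at constant angle to $z'$. Lift this path by $\Psi$ to
\[
 S=\{w:0<\im w<s_4\ell_n(\re w)\}.
\]
Since $\Psi(S)\subset U$, it suffices by the Schwarz--Pick lemma to bound
the hyperbolic length of the lift in $S$.

The upper boundary of $S$ is the graph of a $Bs_4$-Lipschitz function. So
a point $w=x+is\ell_n(x)$ with $s_{-1}\le s\le s_3$ satisfies
\[
 \dist(w,\partial S)\ge\kappa\ell_n(x),\qquad
 \kappa=\min\Bigl(s_{-1},\frac{s_4-s_3}{1+Bs_4}\Bigr).
\]
By \eqref{eq:koebe}, $\rho_S(w)\le2/(\kappa\ell_n(x))$. The vertical part
of the lift therefore has hyperbolic length at most $2s_3/\kappa$. The
other part is a graph over an interval covered by two return intervals.
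Over $I_n(x)$, its Euclidean length is at most $(1+Bs_3)\ell_n(x)$ and
$\rho_S\le2B/(\kappa\ell_n(x))$, by Theorem~\ref{input:dy}(i). We can take
\[
 L=\frac{2s_3+4B(1+Bs_3)}\kappa.\qedhere
\]
\end{proof}

\begin{proposition}[Bounded displacement]\label{prop:displacement}
For every $z\in\overline{\Omega_2}$,
\begin{equation}\label{eq:displacement}
 d_U(z,f^q(z))\le L,\qquad d_U(z,f^Q(z))\le L.
\end{equation}
\end{proposition}

\begin{proof}
Let $j\in\{q,Q\}$, so that $\norm{j\omega}\le\delta_n$. If
$z\in\partial\Omega_2$, then by Lemma~\ref{lem:coordinates} the height of
$f^j(z)$ lies in $(s_1,s_3)$, and its angle is within $2\delta_n$ of
$\vartheta(z)$. Lemma~\ref{lem:paths} gives the bound on
$\partial\Omega_2$.

Let $\chi:U\to\D_1$ be a Riemann map. The functions $u=\chi$ and
$v=\chi\circ f^j$ are holomorphic near $\overline{\Omega_2}$, with values
in $\D_1$. The function
\[
 \log\sinh^2\frac{d_U(z,f^j(z))}2
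 =\log|u-v|^2-\log(1-|u|^2)-\log(1-|v|^2)
\]
is a sum of three subharmonic functions. The maximum principle extends the
bound to $\Omega_2$.
\end{proof}

\section{Small orbits and the fixed point}\label{sec:connected}

The set $P(\varepsilon,Q)$ may have many components, for instance around
small periodic orbits. The next proposition says that the small orbits of
$\Omega_1$ are all found in the central one.

\begin{proposition}[Joining small orbits to the fixed point]
\label{prop:connected}
Let $0<\varepsilon<r/4$. The following holds for all large $n$. If
$z\in\Omega_1$ and $|f^t(z)|\le\varepsilon$ for $0\le t\le3Q$, then
$z\in W(\varepsilon,Q)$.
\end{proposition}

\begin{proof}
By \eqref{eq:thin}, we may assume $4L\varepsilon_n<\varepsilon$. Put
$z_j=f^j(z)$. By Lemma~\ref{lem:nested}, $z_j\in\Omega_2$ for
$0\le j\le Q$, and $z_j\in\Omega_3$ for $0\le j\le2Q$. Let $\mathcal B_j$
be the open hyperbolic ball in $U$ with center $z_j$ and radius $2L$, and
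set
\[
 Y=\bigcup_{0\le j<q+Q}\mathcal B_j.
\]

The set $Y$ is connected. Indeed, Proposition~\ref{prop:displacement}
shows that $\mathcal B_j$ meets $\mathcal B_{j+q}$ when $0\le j<Q$, and
meets $\mathcal B_{j-Q}$ when $Q\le j<q+Q$. In both cases the new index is
$j+q$ modulo $q+Q$. Since $q$ and $Q$ are coprime, these steps visit every
index.

For $0\le t\le Q+1$, the map $f^t$ sends $U$ into $\Omega_6$, by
Lemma~\ref{lem:nested}. If $\zeta\in\mathcal B_j$, the Schwarz--Pick lemma
and \eqref{eq:inradius} give
\[
 |f^t(\zeta)-z_{j+t}|\le4L\varepsilon_n<\varepsilon.
\]
Here $j+t\le q+2Q\le3Q$, so $|f^t(\zeta)|<2\varepsilon$. Thus $Y$ and
$f(Y)$ both lie in $P(\varepsilon,Q)$. They are connected and both contain
$z_1$. Hence they lie in a single component $W'$ of $P(\varepsilon,Q)$,
and we must show that $0\in W'$.

The domain $W'$ is simply connected. To see this, take a Jordan curve in
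$W'$. By induction on $t\le Q$ and the maximum principle, $f^t$ is defined
and has modulus less than $2\varepsilon$ inside the curve. So the inside
of the curve belongs to $W'$.

Suppose that $0\notin W'$, and choose a branch of the logarithm on $W'$.
The continuous function
\[
 \frac1{2\pi}\im\bigl(\log f(\zeta)-\log\zeta\bigr)-a(\zeta)
\]
takes integer values on $Y$, so it is a constant $k$. Summing over
$z_0,\ldots,z_{q-1}$ and using \eqref{eq:a-small}, we obtain
\begin{equation}\label{eq:log-lower}
 \frac1{2\pi}|\log z_q-\log z_0|
 \ge\Bigl|\sum_{j=0}^{q-1}\bigl(a(z_j)+k\bigr)\Bigr|
 \ge\frac{q\norm{\alpha}}2.
\end{equation}

On the other hand, the exponential is injective on the simply connected
domain $\log W'$, so $\inr(\log W')\le\pi$. By \eqref{eq:inradius} and the
inclusion $\mathcal B_0\subset W'$,
\[
 |\log z_q-\log z_0|\le2\pi\,d_{W'}(z_0,z_q)
 \le2\pi\,d_{\mathcal B_0}(z_0,z_q).
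\]
A Riemann map of $U$ sending $z_0$ to $0$ takes $\mathcal B_0$ to the disk
of radius $\tanh L$. By \eqref{eq:displacement}, it takes $z_q$ to a point
of modulus at most $\tanh(L/2)$. Therefore
\begin{equation}\label{eq:log-upper}
 \frac1{2\pi}|\log z_q-\log z_0|\le L',\qquad
 L'=2\operatorname{artanh}\frac{\tanh(L/2)}{\tanh L}.
\end{equation}
The constant $L'$ depends neither on $n$ nor on $z$. The inequalities
\eqref{eq:log-lower} and \eqref{eq:log-upper} are incompatible as soon as
$q_n>2L'/\norm{\alpha}$. For such $n$ we conclude that $0\in W'$.
\end{proof}

\begin{proposition}[Existence of the disks]\label{prop:disks}
Every Cremer germ has quasi-invariant disks.
\end{proposition}

\begin{proof}
Given $r$, $\varepsilon$ and $m$, take $n$ so large that $q_n\ge m$, that
$2L\varepsilon_n\le\varepsilon$, and that
Proposition~\ref{prop:connected} applies. Set
\[
 V=\Omega_1,\qquad \Gamma=\{\sigma=s_1\},\qquad
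 \An=\{s_0\le\sigma\le s_2\}.
\]
Then $\overline V\cup\An=\overline{\Omega_2}$. Four applications of
Lemma~\ref{lem:nested} show that its iterates of order $|t|\le4Q$ lie in
$\Omega_6\subset\D_{2r}$. The inclusion $f^t(\Gamma)\subset\An$ for
$0\le t\le q$ follows from Lemma~\ref{lem:coordinates}. This proves (a).
Property (c) is Proposition~\ref{prop:connected}.

Since $V$ contains $K$, which meets $\partial\D_r$, there is a point
$z_*\in\Gamma$ with $|z_*|\ge r$. The angle of $f^q(z_*)\in\An$ is within
$2\delta_n$ of $\vartheta(z_*)$. The path of Lemma~\ref{lem:paths} between
these two points lies in $\An$, and its Euclidean length is at most
$2L\varepsilon_n\le\varepsilon$. This proves (d).

Finally, let $z\in\An$. The points $j\omega$, $0\le j<Q$, cut $\R/\Z$ into
arcs of lengths $\delta_n$ and $\delta_n+\delta_{n+1}$, both less than
$2\delta_n$. So for some $0\le j<Q$ we have
\[
 \norm{\vartheta(z)+j\omega-\vartheta(z_*)}\le\delta_n.
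\]
By Lemma~\ref{lem:coordinates}, the height of $f^j(z)$ lies in
$(s_{-1},s_3)$, and its angle is within $2\delta_n$ of $\vartheta(z_*)$.
Lemma~\ref{lem:paths} and \eqref{eq:inradius} give
$|f^j(z)-z_*|\le\varepsilon<r/4$. This proves (b).
\end{proof}

\section{Parabolic germs}\label{sec:parabolic}

We return to the setting of Section~\ref{sec:center}, and assume in this
section that $f$ and $g$ are both holomorphic and parabolic. Let $q\ge1$
be an integer such that $q\alpha$ and $q\beta$ are integers.

\begin{quoted}[Leau--Fatou flower {\cite[Section 10]{Milnor}}]
\label{input:flower}
For the parabolic germ $f$:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item If the forward orbit of $z\ne0$ tends to $0$, then, uniformly on a
      neighborhood of $z$, the iterates $f^t$ tend to $0$ and the
      directions $f^{qt}/|f^{qt}|$ tend to a constant.
\item Every neighborhood of $0$ contains attracting and repelling petals
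      whose union is a punctured neighborhood of $0$. An attracting petal
      is a connected open set, mapped into itself by $f^q$, whose forward
      orbits tend to $0$. A repelling petal is an attracting petal for
      $f^{-1}$.
\end{enumerate}
\end{quoted}

Fix a small open neighborhood $\mathcal N$ of $0$ in $\C\times X$, and put
$\mathcal N'=h(\mathcal N)$. A point of $\mathcal N$ is \emph{attracted}
if its forward orbit under $f\times A$ stays in $\mathcal N$ and tends to
$0$. Attracted points of $\mathcal N'$ are defined in the same way, and
$h$ is a bijection between the two sets of attracted points.

\begin{lemma}[Petals are recognized by the conjugacy]\label{lem:petals}
If $p\in\mathcal N$ is attracted, then $\pi(p)\ne0$ if and only if
$\pi h(p)\ne0$.
\end{lemma}

\begin{proof}
Let $X_s$ and $X'_s$ be the stable subspaces of $A$ and $A'$. Attracted
points lie in $\C\times X_s$ and $\C\times X'_s$ respectively. Suppose
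that $p$ is attracted and $\pi(p)\ne0$. By
Theorem~\ref{input:flower}(i), $p$ has an open neighborhood $Z$ in
$\C\times X_s$ consisting of attracted points. So $h$ injects $Z$
continuously into $\C\times X'_s$.

Such points exist for both germs, by Theorem~\ref{input:flower}(ii).
Invariance of domain therefore gives $\dim X_s=\dim X'_s$, and shows that
$h(Z)$ is open in $\C\times X'_s$. If $\pi h(p)=0$, then $\pi h(Z)$ is a
neighborhood of $0$ on which the forward iterates of $g$ are defined and
uniformly bounded. This is impossible for a parabolic germ. Indeed, if
$g^q(w)=w+\gamma w^{\nu}+\cdots$ with $\gamma\ne0$, then the coefficient
of $w^\nu$ in $g^{qt}$ is $t\gamma$, contrary to Cauchy's estimate. The
converse follows by exchanging the two germs.
\end{proof}

\begin{proposition}[Invariance in the parabolic case]\label{prop:parabolic}
If $f$ and $g$ are parabolic, then $\beta\equiv\pm\alpha\pmod1$.
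\end{proposition}

\begin{proof}
Let $z$ belong to a sufficiently small attracting petal of $f$, and put
\[
 p_\tau(z)=h^{-1}\bigl(\varphi(z),\tau\eta(z)\bigr).
\]
The forward orbit of this point is the sequence $p_\tau(f^t(z))$, so
$p_\tau(z)$ is attracted. Lemma~\ref{lem:petals}, applied to
$p_1(z)=(z,0)$, gives $\varphi(z)\ne0$. Applied next to $p_\tau(z)$, it
gives $\Theta_\tau(z)\ne0$. The inverse germs give the same conclusions on
the repelling petals.

Thus $\varphi$ and all the $\Theta_\tau$ have no zero in a fixed punctured
neighborhood of $0$. By symmetry, the same is true of $\psi$. The local
degrees of $\varphi$ and $\psi$ at $0$ are therefore defined, and the
homotopy $\Theta_\tau$ shows that their product is $1$. Let $D=\pm1$ be
the local degree of $\varphi$.

Let $2\pi\theta$ be a continuous argument of $\varphi(z)/z^D$ on a small
punctured disk. On a smaller punctured disk, \eqref{eq:cocycle} holds with
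a constant integer $k$. Choose a point $z$ in a small attracting petal,
and a path $J$ in that petal from $z$ to $f^q(z)$. Since the orbit of $z$
tends to $0$, summing \eqref{eq:cocycle} gives
\[
 \theta(f^{qt+q}(z))-\theta(f^{qt}(z))\longrightarrow q(\beta-D\alpha+k)
 \qquad(t\to\infty).
\]
The left side is the change of $\theta$ along $f^{qt}(J)$. Apply
Theorem~\ref{input:flower}(i) to $f$ on $J$, and to $g$ on $\varphi(J)$.
These sets are compact and connected. So the directions of $f^{qt}$ and of
$\varphi\circ f^{qt}=g^{qt}\circ\varphi$ converge to constants, uniformly
on $J$. The change of $\theta$ along $f^{qt}(J)$ therefore tends to zero,
and $\beta-D\alpha+k=0$.
\end{proof}

\section{Topological invariance}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorems~\ref{input:reduction} and \ref{input:lrt}, the germs $F$ and
$G$ are topologically conjugate to products $f\times A$ and $g\times A'$.
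Here $f$ and $g$ are holomorphic, with multipliers $\lambda(F)$ and
$\lambda(G)$, and $A$ and $A'$ are hyperbolic. We are thus in the setting
of Section~\ref{sec:center}.

If $f$ is linearizable, a holomorphic change of coordinate makes it a
rotation, which has quasi-invariant disks. If $f$ is a Cremer germ, it has
them by Proposition~\ref{prop:disks}. In both cases
Proposition~\ref{prop:criterion} gives \eqref{eq:main}. If $g$ is
linearizable or Cremer, we exchange the roles of $F$ and $G$. The only
case left is that of two parabolic germs, which is
Proposition~\ref{prop:parabolic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Replace $F$ by $f\times A$ as before. Now $f$ is linearizable or Cremer,
so we may assume that it has quasi-invariant disks. By
Theorem~\ref{input:reduction}, $G$ is topologically conjugate to
$g\times A'$, where $g$ is a planar $C^1$ germ with eigenvalues
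$\mu,\bar\mu$. In a suitable linear coordinate, $g(w)=\mu w+o(w)$.
Proposition~\ref{prop:criterion} requires nothing more of $g$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:class}]
We use the same models, in which $A$ and $A'$ are complex linear. By
Theorem~\ref{thm:main}, we may assume \eqref{eq:main} in both directions
of the proof. By Brjuno's theorem \cite{Brjuno}, each of $f$ and $g$ is
then linearizable or parabolic.

Suppose that $\lambda(F)$ has order $q$. Then $m(F)=\infty$ exactly when
$f^q=\id$. Otherwise $m(F)$ is the fixed-point index of $F^q$. This equals
the index of $f^q$, because the complex linear map $A^q$ has index $1$.
So $m(F)=m(f)$, and this number is a topological invariant.

Assume that $F$ and $G$ are conjugate. A small invariant disk or
attracting petal is an open set whose forward orbits under $f$ stay close
to $0$. The map $h$ injects its product with a small ball of $X_s$ into
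$\C\times X'_s$. Invariance of domain gives $s(F)\le s(G)$, and equality
follows by symmetry.

Conversely, assume that the invariants agree. Complex linear hyperbolic
maps with the same stable and unstable dimensions are topologically
conjugate, so $A$ is conjugate to $A'$. Replacing $g(w)$ by
$\overline{g(\bar w)}$ if necessary, we may suppose $f'(0)=g'(0)$. Either
$f$ and $g$ are both linearizable, or they are both parabolic with
$m(f)=m(g)$. In the second case they are topologically conjugate by the
theorem of Camacho and Shcherbakov \cite{Camacho,Shcherbakov}, which
states that the multiplier and this multiplicity determine the topological
class of a parabolic germ.
\end{proof}

\section{Further questions}\label{sec:further}

The arguments above leave the following questions unanswered.

\medskip
\textbf{Several neutral eigenvalues.}

\medskip

The examples of \cite{CS} have finite order. Are the neutral eigenvalues
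topological invariants, up to complex conjugation, when there are several
of them and they satisfy no resonance relation? Our proof needs a center
of real dimension two for both germs. In particular, it does not show that
a holomorphic germ conjugate to a semi-hyperbolic one is itself
semi-hyperbolic.

\medskip
\textbf{Cancellation of the hyperbolic factor.}

\medskip

If $f\times A$ and $g\times A'$ are topologically conjugate and $f$ and
$g$ are Cremer germs, we have shown that their multipliers are equal or
complex conjugate. We do not know whether $f$ and $g$ must themselves be
topologically conjugate.

\end{document}
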